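\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{eg}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\OC}{\mathcal{O}\mathbf{C}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}

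\title{Griffiths positivity and monodromy of de Rham $p$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Griffiths bundle of a de Rham $p$-adic local system is nef, and is ample when the semisimplified Kodaira--Spencer map is injective. No geometric origin or good reduction is assumed. More precisely, the graded Higgs bundle of a geometrically semisimple de Rham local system is that of a polarized complex variation of Hodge structures with the same algebraic monodromy group. We also prove that the $p$-adic Riemann--Hilbert functor preserves algebraic monodromy groups. Applications include $p$-adic criteria for complex hyperbolicity and uniformization.
\end{abstract}

\tableofcontents

\section{Introduction}

The relative Fontaine--Mazur conjecture of Liu and Zhu \cite{LZ} leads to the following question:
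\vskip1em
\textit{Do the Hodge bundles of a de Rham $p$-adic local system have the positivity that Griffiths established for families of projective varieties?}
\vskip1em

For the cohomology of a smooth projective family the answer is yes. The comparison theorems identify the $p$-adic Hodge bundles with the usual ones, and Griffiths computed the curvature of the Hodge metric \cite{Gr}. Diao, Lan, Liu and Zhu \cite{DLLZ} made the same identification for the standard local systems on Shimura varieties.

A general de Rham local system comes with neither a family of varieties nor a metric. Such local systems are plentiful: Petrov \cite{Pe} shows that every geometrically irreducible $\overline{\Q}_p$-local system on a smooth variety over a $p$-adic field becomes de Rham after a twist. Over a number field they are conjectured to be geometric, which would imply positivity. We prove positivity unconditionally. The result holds over $p$-adic fields, where de Rham local systems need not be geometric.

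\subsection{The Griffiths bundle}
Let $K/\Q_p$ be a finite extension and $X/K$ a smooth, geometrically connected, quasiprojective variety. By \cite{LZ,DLLZ}, a de Rham local system $\bL$ on $X$ determines a filtered flat bundle $(D,\nabla,\Fil^\bullet)$. Its associated graded is a Higgs bundle
\[
E=\bigoplus_i E^i,\qquad \theta:E^i\to E^{i-1}\otimes\Omega^1_X.
\]
Let $\bar X$ be a smooth projective compactification with simple normal crossing boundary $\partial$. If the geometric monodromy along $\partial$ is unipotent, then $D$ and $E$ extend canonically to $\bar X$. Unipotence can always be arranged by a finite \'etale cover.

\begin{definition}
The \emph{Griffiths bundle} of $\bL$ is $\lambda=\bigotimes_i(\det E^i)^{\otimes i}$. The \emph{semisimplified Kodaira--Spencer map} $\kappa:T_X\to\End(E^{\mathrm{ss}})$ is the Higgs field attached to the sum $\bL^{\mathrm{ss}}$ of the Jordan--H\"older factors of $\bL$.
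\end{definition}

\subsection{Main results}
Our first theorem answers the question above.

\begin{theorem}\label{positivity}
Let $\bL$ be a de Rham local system on $X$ with unipotent monodromy along $\partial$.
\begin{enumerate}
\item The line bundle $\lambda$ is nef on $\bar X$.
\item Let $Z\subset\bar X_{\bar K}$ be an irreducible subvariety meeting $X$. If $\kappa$ is injective on a general tangent space of $Z$, then $\lambda|_Z$ is big. The converse holds if $Z$ is a curve.
\item If $\kappa$ is injective at every point of $X$, then the global sections of a power of $\lambda$ embed $X$ in a projective space.
\end{enumerate}
\end{theorem}

It follows from a more precise statement. Fix a field isomorphism $\iota:\Cp\to\C$, and write $X_\C$ for the resulting complex variety. Fix $x\in X(K)$, let $V=\bL_{\bar x}$, and let $G\subset\GL(V)$ be the Zariski closure of the image of $\pi_1(X_{\bar K},\bar x)$.

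\begin{theorem}\label{variation}
Let $\bL$ be a geometrically semisimple de Rham local system on $X$. There is a polarized complex variation of Hodge structures $\V$ on $X_\C$ whose graded Higgs bundle is $(E,\theta)_\C$. The Hodge--Tate decomposition at $x$ identifies its algebraic monodromy group with $G_\C$.
\end{theorem}

We also determine the differential Galois group $G_\dR\subset\GL(D_x)$ of the connection $(D,\nabla)$. Here semisimplicity is not needed.

\begin{theorem}\label{groups}
For every de Rham local system $\bL$ on $X$, the comparison isomorphism $V\otimes B_\dR\cong D_x\otimes_K B_\dR$ identifies $G$ with $G_\dR$. In particular, $V$ is absolutely irreducible under $\pi_1(X_{\bar K},\bar x)$ if and only if $(D,\nabla)_{\bar K}$ is irreducible.
\end{theorem}

\subsubsection{Applications}
Theorem \ref{variation} turns $p$-adic information into statements about complex points.

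\begin{corollary}\label{hyperbolic}
Let $\bL$ be a de Rham local system on $X$. If $\kappa$ is generically injective, then $\Omega^1_{\bar X}(\log\partial)$ and $K_{\bar X}+\partial$ are big. If $\kappa$ is injective at every point, then $X_\C$ is Kobayashi hyperbolic for every $\iota$.
\end{corollary}

\begin{corollary}\label{uniform}
Let $X$ be projective and let $\bL$ be geometrically semisimple and de Rham. Suppose that $E=E^1\oplus E^0$, with summands of ranks $a$ and $b$, and that $\theta:T_X\to\Hom(E^1,E^0)$ is an isomorphism. Then the universal cover of $X_\C$ is the bounded symmetric domain of $U(a,b)$.
\end{corollary}

\begin{corollary}\label{rigid}
Let $X$ be projective and let $\bL$ be de Rham, with $V$ absolutely irreducible under $G$. If $(D,\nabla)_\C$ underlies a polarizable complex variation of Hodge structures, then its Hodge filtration is $\Fil^\bullet$ up to a shift. This applies whenever $\det\bL$ has finite geometric monodromy and $H^1(X_{\bar K},\End^0\bL)=0$.
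\end{corollary}

\subsection{Comparison with the conjecture of Diao--Lan--Liu--Zhu}
For local systems defined over a number field, \cite[Conjecture 1.4]{DLLZ} predicts that $D_\C$ is the flat bundle attached to $\bL$ by the classical Riemann--Hilbert correspondence, and that $\Fil^\bullet$ makes it a variation of Hodge structures. Theorem \ref{groups} proves the first prediction at the level of monodromy groups. Theorem \ref{variation} proves the second after passing to the associated graded.

We do not prove the conjecture itself. In general we do not identify the connection of $\V$ with $\nabla$, and we do not show that $\bL$ underlies a variation. The latter is false over $p$-adic fields (Example \ref{eg tate}). Nor can nefness in Theorem \ref{positivity} be improved to semiampleness (Example \ref{eg surface}).

\subsection{An outline of the proof}
The main point is to show that $(E,\theta)$ is polystable. This takes three steps.
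\begin{enumerate}
\item On a curve, a power of any degree zero line bundle is trivial modulo $p$ on a model. It follows that on the profinite cover trivializing $\bL$, a nonzero section of such a line bundle has no zeros.
\item We apply this to the determinant of a Higgs subsheaf of $E$. We find that its degree is at most zero, and that a subsheaf of degree zero comes from a subrepresentation of $V\otimes\Cp$. This bounds the length of $(E,\theta)$ by the length of $V\otimes\Cp$.
\item When $\bL$ is geometrically semisimple, its endomorphisms split $(E,\theta)$ into exactly that many summands. Each summand is therefore stable.
\end{enumerate}
Stability is an algebraic condition, so it can be transported along $\iota$. The Kobayashi--Hitchin correspondence then supplies the missing metric.

\subsection{Comparison with past work}
The functors we study are due to Scholze \cite{Sch}, Liu--Zhu \cite{LZ} and Diao--Lan--Liu--Zhu \cite{DLLZ}. Their comparison theorems show that $G$ and $G_\dR$ have the same tensor invariants. This does not imply equality, since a parabolic subgroup has the same invariants as the ambient group.

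Semistability has appeared in several forms. Faltings \cite{Fa} discusses it for the Higgs bundles of representations on curves, and Lan--Sheng--Zuo \cite{LSZ} prove it for periodic Higgs bundles, which include the reductions of graded Fontaine--Laffaille modules. The behaviour of degree zero line bundles on profinite covers goes back to Deninger--Werner \cite{DW} and Faltings, and was developed by W\"urthen \cite{Wu} and Heuer \cite{He}. Our first step is a logarithmic version of their argument. For proper curves the second step is close to the circle of ideas in \cite{Fa,Xu}. To our knowledge, Theorems \ref{positivity}, \ref{variation} and \ref{groups} have not been established for general de Rham local systems.

On the complex side we rely on Simpson \cite{Si90,Si92} and Mochizuki \cite{Mo}. Theorem \ref{positivity}(3) is a $p$-adic counterpart, for immersive period maps, of the ampleness theorem of Bakker--Brunebarbe--Tsimerman \cite{BBT}.

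\subsection{Outline}
Section \ref{sec curves} recalls the $p$-adic input and treats curves. Section \ref{sec variation} constructs the variation and proves Theorem \ref{variation}. Section \ref{sec groups} proves Theorem \ref{groups}. Section \ref{sec positivity} contains the proofs of Theorem \ref{positivity} and the corollaries, followed by examples.

\subsection{Notation}
A local system means $\bL_0\otimes\Q_p$ for a lisse $\Z_p$-sheaf $\bL_0$. We replace $K$ by a finite extension whenever convenient, and we fix a generator of $\Z_p(1)$ over $\bar K$. The letter $m$ denotes the length of $V\otimes\Cp$ as a representation of $\pi_1(X_{\bar K},\bar x)$. We say that $\bL$ is \emph{unipotent at infinity} if its geometric monodromy along $\partial$ is unipotent. By Grothendieck's quasi-unipotence argument this holds whenever $\bL_0/p^2$ is trivial.

\section{Higgs subsheaves on curves}\label{sec curves}

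The purpose of this section is to prove the following.

\begin{theorem}\label{curves}
Let $X$ be a curve and let $\bL$ be de Rham and unipotent at infinity. Then $(E,\theta)$ is semistable of degree zero on $\bar X_{\bar K}$. Every chain $0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_l=E_{\bar K}$ of degree zero Higgs subsheaves has $l\le m$.
\end{theorem}

\subsection{Reminder on the $p$-adic Riemann--Hilbert functor}
In this subsection $X$ has any dimension. Let $Y$ be the adic space of $\bar X_{\Cp}$, with the log structure given by $\partial$. Its pro-Kummer \'etale site carries the completed structure sheaves $\hO^+\subset\hO$ and the period sheaf $\OC=\gr^0\cO\mathbb{B}_{\dR,\log}$. The last is locally a polynomial algebra over $\hO$. It has an $\hO$-linear logarithmic Higgs field whose kernel is $\hO$ \cite[\S\S2.3--2.4]{DLLZ}.

\begin{theorem}[{\cite[Theorem 1.1 and \S\S3.2--3.4]{DLLZ}}]\label{input}
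The assignment $\bL\mapsto(D,\nabla,\Fil^\bullet)$ is an exact tensor functor from de Rham local systems to filtered regular flat bundles. It commutes with pull-back, and over a point it is Fontaine's functor. Moreover:
\begin{enumerate}
\item There are natural isomorphisms $H^i(X_{\bar K},\bL)\otimes B_\dR\cong H^i_\dR(X,D)\otimes_KB_\dR$.
\item If $\bL$ is unipotent at infinity, then $D$ extends to $\bar X$ with nilpotent residues, and $\Fil^\bullet$ extends by subbundles. On such local systems $\bL\mapsto E$ is an exact tensor functor. There is a natural isomorphism on $Y$, compatible with tensor products and Higgs fields,
\begin{equation}\label{HT}
\bL\otimes_{\Q_p}\OC\cong E\otimes_{\cO_{\bar X}}\OC .
\end{equation}
\item In the setting of (2), the map \eqref{HT} induces an isomorphism
\[
H^0(X_{\bar K},\bL)\otimes\Cp\cong H^0(\bar X,E)^{\theta=0}\otimes_K\Cp.
\]
\end{enumerate}
\end{theorem}

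The extension in (2) is Deligne's canonical extension, so it also commutes with pull-back. Its rational Chern classes vanish \cite[Appendix B]{EV}, and hence so do those of $E$. Let $A$ be the algebra of $G$-equivariant endomorphisms of $V$. Applying (1) and (3) to $\End\bL$ gives isomorphisms of algebras
\begin{equation}\label{algebras}
A\otimes B_\dR\cong\End(D,\nabla)\otimes_KB_\dR,\qquad A\otimes\Cp\cong\End(E,\theta)\otimes_K\Cp .
\end{equation}

\subsection{Line bundles on a profinite cover}
For the rest of this section $X$ is a curve. Let $Y_i\to Y$ be the connected pointed Galois cover corresponding to the kernel of the geometric monodromy of $\bL_0/p^i$. It is finite Kummer \'etale. Put $\tilde Y=\varprojlim Y_i$, so that $\bL|_{\tilde Y}$ is constant with fiber $V$.

The primitive comparison theorem (\cite[Theorem 5.1]{Sch}, and \cite[\S6.2]{DLLZ2} in the logarithmic case) says that $\cO_{\Cp}/p\to H^0(Y_i,\cO^+/p)$ is an almost isomorphism. Passing to the colimit, we see that the kernel and cokernel of
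\begin{equation}\label{almost}
\cO_{\Cp}/p\longrightarrow H^0(\tilde Y,\hO^+/p)
\end{equation}
are killed by the maximal ideal of $\cO_{\Cp}$.

\begin{lemma}\label{modp}
Let $\cN$ be an invertible $\hO^+$-module on $\tilde Y$ with $\cN/p\cong\hO^+/p$. Then every nonzero global section of $\cN[1/p]$ generates $\cN[1/p]$. In particular, $H^0(\tilde Y,\hO)=\Cp$.
\end{lemma}
\begin{proof}
Let $u$ be a nonzero section. The object $\tilde Y$ is quasicompact, and $H^0(\tilde Y,\cN)$ is $p$-adically separated. After multiplying $u$ by a constant, we may therefore assume that it lies in $H^0(\tilde Y,\cN)$ and is not divisible by $p^{1/4}$.

By \eqref{almost}, the reduction of $p^{1/4}u$ modulo $p$ is the class of a constant $c\in\cO_{\Cp}$. If $c$ were divisible by $p^{1/2}$, then $u$ would be divisible by $p^{1/4}$. This would hold locally, and hence globally because $\cN$ is torsion-free. Thus $|c|>|p|^{1/2}$. In a local generator $e$ lifting the trivialization of $\cN/p$, we have
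\[
p^{1/4}u=c\,\bigl(1+(p/c)f\bigr)\,e,\qquad f\in\hO^+ .
\]
The middle factor is a unit by completeness, which proves the first claim.

For the second, choose a $\Cp$-point $y$ of $\tilde Y$ above $X$. If $f\in H^0(\tilde Y,\hO)$, then $f-f(y)$ is not a unit, so it is zero.
\end{proof}

\begin{lemma}\label{degzero}
Let $N$ be a line bundle of degree zero on $\bar X_{\bar K}$. Every nonzero element of $H^0(\tilde Y,N\otimes\hO)$ generates $N\otimes\hO$, and this space has dimension at most one over $\Cp$.
\end{lemma}
\begin{proof}
We may assume that $N$ is defined over $K$ and that $\bar X$ has a semistable model $\mathcal{X}/\cO_K$ with a section. Then $P=\Pic^0_{\mathcal{X}/\cO_K}$ is a smooth group scheme whose generic fiber is the Jacobian $J$ \cite[\S9.4]{BLR}. The kernel of $P(\cO_K)\to P(\cO_K/p)$ is open in the compact group $J(K)$, so it has finite index. Hence some $N^{\otimes k}$ with $k\geq1$ extends to a line bundle on $\mathcal{X}$ which is trivial modulo $p$. Lemma \ref{modp} applies to the pull-back of this extension.

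Let $t$ be a nonzero section of $N\otimes\hO$. Since $\hO$ is reduced on log affinoid perfectoid objects, $t^k$ is nonzero. It is therefore a generator, and so is $t$. Any other section is a multiple of $t$ by an element of $H^0(\tilde Y,\hO)=\Cp$.
\end{proof}

\subsection{Proof of Theorem \ref{curves}}
We already know that $\deg E=0$. Let $F\subset E_{\bar K}$ be a Higgs subsheaf of rank $r>0$ with $\deg F\ge0$. Choose an effective divisor $Z$ of degree $\deg F$ supported in $X$. Put $M=(\det F)(-Z)$, and let $j:M\to\bigwedge^rE_{\bar K}$ be the inclusion.

The Higgs field of $\bigwedge^rE$ lowers the grading, so it is nilpotent. It preserves the rank one subsheaf $\det F$, and therefore kills it. Under \eqref{HT}, the map $j$ thus becomes a nonzero section of $\bigwedge^r\bL\otimes\OC\otimes M^{-1}$ killed by the Higgs field. Restricted to $\tilde Y$, it is an element
\[
s\in\textstyle\bigwedge^rV\otimes_{\Q_p}H^0(\tilde Y,M^{-1}\otimes\hO).
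\]
By Lemma \ref{degzero} we can write $s=v\otimes t$, where $0\ne v\in\bigwedge^rV\otimes\Cp$ and $t$ is a generator. So $s$ vanishes nowhere. By construction it vanishes above $Z$, which forces $Z=0$. This proves semistability.

Now suppose that $\deg F=0$. The saturation of $F$ has degree at most zero, so $F$ is a subbundle. It is the kernel of exterior multiplication by $j$, and this remains true after any base change. Let $W_F\subset V\otimes\Cp$ be the kernel of exterior multiplication by $v$. Since $t$ is a generator, \eqref{HT} gives
\[
F\otimes\OC=W_F\otimes_{\Cp}\OC\qquad\text{on }\tilde Y.
\]
This identity determines $W_F$ and shows that $\dim W_F=r$. Its left side is defined on $Y$, so $W_F$ is stable under $\pi_1(X_{\bar K},\bar x)$. Finally, $F\subsetneq F'$ implies $W_F\subsetneq W_{F'}$. A chain as in the theorem therefore gives a chain of subrepresentations of the same length. \qed

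\section{Construction of the variation}\label{sec variation}

We now allow $X$ to have any dimension $n$, and prove Theorem \ref{variation}. Fix a very ample line bundle $H$ on $\bar X$.

\subsection{Polystability}

\begin{proposition}\label{polystable}
Let $\bL$ be geometrically semisimple and de Rham.
\begin{enumerate}
\item If $\bL$ is unipotent at infinity, then $(E,\theta)_{\bar K}$ is a direct sum of $\mu_H$-stable logarithmic Higgs bundles of degree zero.
\item The connection $(D,\nabla)$ is semisimple.
\end{enumerate}
\end{proposition}
\begin{proof}
Semisimplicity of a connection can be checked on a finite \'etale Galois cover. In both parts we may therefore assume that $\bL$ is unipotent at infinity.

The algebra $A\otimes\Cp$ is a product of matrix algebras whose sizes add up to $m$. By \eqref{algebras}, the same is true of $\End(E,\theta)\otimes\bar K$ and of $\End(D,\nabla)\otimes\bar K$. We obtain decompositions into $m$ nonzero summands
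\[
(E,\theta)_{\bar K}=E_1\oplus\dots\oplus E_m,\qquad (D,\nabla)_{\bar K}=D_1\oplus\dots\oplus D_m .
\]
Let $\bar C\subset\bar X_{\bar K}$ be a general intersection of $n-1$ members of $|H|$, and put $C=\bar C\cap X$. The Lefschetz theorem for quasiprojective varieties \cite{GM} shows that $\pi_1(C)\to\pi_1(X_{\bar K})$ is surjective. So Theorem \ref{curves} applies to $\bL|_C$ with the same value of $m$.

Each $E_j|_{\bar C}$ is a summand of a semistable Higgs bundle of degree zero, so it is semistable of degree zero. It is in fact stable, since otherwise there would be a chain of length greater than $m$. Given a saturated Higgs subsheaf $0\ne F\subsetneq E_j$, choose $\bar C$ inside the locus where $F$ is a subbundle. Then $\deg_HF=\deg F|_{\bar C}<0$. This proves (1).

For (2), consider a subconnection of $D|_C$. Its saturation on $\bar C$ is stable under the logarithmic connection and has nilpotent residues, so it has degree zero. Its associated graded for the induced filtration is a degree zero Higgs subsheaf of $E|_{\bar C}$ of the same rank. By Theorem \ref{curves}, the connection $D_{\bar K}$ has length at most $m$. Hence every $D_j$ is irreducible.
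\end{proof}

\subsection{Reminder on harmonic metrics}
Let $(E,\theta)$ be a logarithmic Higgs bundle on $(\bar X_\C,\partial_\C)$, with the trivial parabolic structure. Call a hermitian metric on $E|_{X_\C}$ \emph{adapted} if the following holds near each point of the boundary. If $f$ is a local equation of $\partial$, then for every $\epsilon>0$ the Gram matrix of a local frame and its inverse are $O(|f|^{-\epsilon})$.

\begin{theorem}[{Simpson \cite{Si90} for curves; Mochizuki \cite[Theorems 1.4 and 6.5]{Mo}}]\label{KH}
Suppose that $(E,\theta)=\bigoplus_jE_j\otimes_\C M_j$, where the $E_j$ are pairwise non-isomorphic and $\mu_H$-stable of degree zero. If $n\ge2$, suppose also that $\ch_2(E)\cdot H^{n-2}=0$. Then each $E_j$ has an adapted pluriharmonic metric $h_j$. The adapted pluriharmonic metrics on $E$ are exactly the metrics $\bigoplus h_j\otimes g_j$, with $g_j$ a constant metric on $M_j$.
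\end{theorem}

In \cite{Mo} the condition on $\ch_2$ is imposed on each stable summand. This is equivalent to ours, since the Bogomolov--Gieseker inequality and the Hodge index theorem give $\ch_2(E_j)\cdot H^{n-2}\le0$ for every $j$.

\subsection{Proof of Theorem \ref{variation}}
Choose a geometrically connected finite \'etale Galois cover $X'\to X$, with group $\Gamma$, on which $\bL$ is unipotent at infinity. Choose a $\Gamma$-equivariant log smooth projective compactification $\bar X'$, and write $E'$ for the Higgs bundle on it. Stability is preserved by extensions of algebraically closed fields, and the rational Chern classes of $E'$ vanish. By Proposition \ref{polystable}, Theorem \ref{KH} applies to $E'_\C$.

The adapted pluriharmonic metrics form a finite-dimensional convex cone, on which $\Gamma$ acts. The circle group also acts, with $t$ acting on $E'^{\,i}$ by $t^i$. Indeed, this automorphism multiplies $\theta$ by a scalar of modulus one, which does not affect pluriharmonicity. Averaging gives a metric $h$ which is $\Gamma$-invariant and for which the grading is orthogonal.

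The operator $\partial_h+\bar\partial+\theta+\theta^*$ is flat. It satisfies Griffiths transversality and preserves the hermitian form $\sum_i(-1)^ih|_{E'^{\,i}}$. It therefore defines a polarized complex variation of Hodge structures, which descends to the required variation $\V$ on $X_\C$.

It remains to compare monodromy groups. The algebraic monodromy group of $\V$ is reductive \cite[\S1]{De}, and so is $G$. It suffices to show that they have the same invariants in every space $T=V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. We write $T\V$ and $TE'$ for the corresponding tensor constructions. By Theorem \ref{input}(3), and after taking $\Gamma$-invariants, we must show that on $X'_\C$
\[
\{\text{flat sections of }T\V\}=H^0(\bar X'_\C,TE')^{\theta=0}.
\]
The bundle $TE'$ is polystable by Proposition \ref{polystable}, and its induced metric is adapted and pluriharmonic. The sections on the right span its trivial isotypic summand. By Theorem \ref{KH} this summand is orthogonal to the others and carries a constant metric, so these sections are flat.

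Conversely, the Hodge components of a flat section are flat, by the theorem of the fixed part \cite[\S1]{De}. Each component is a holomorphic section of $TE'$ killed by $\theta$, and it has constant Hodge norm. Since the metric is adapted, it extends over $\bar X'_\C$. \qed

\section{Monodromy groups}\label{sec groups}

In this section we deduce Theorem \ref{groups} from Proposition \ref{polystable}(2). Let $B$ be an algebraic closure of $B_\dR$. We regard $G$ and $G_\dR$ as subgroups of $\GL(V\otimes B)$.

\begin{lemma}\label{tannaka}
We have $G_\dR\subset G$. Moreover, for every representation $U$ of $G_B$:
\begin{enumerate}
\item $U^{G_\dR}=U^G$;
\item if $U$ is irreducible under $G$, then it is irreducible under $G_\dR$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde G$ be the Zariski closure of the image of the full fundamental group $\pi_1(X,\bar x)$. It contains $G$ as a normal subgroup. Every $\Q_p$-representation $W$ of $\tilde G$ defines a de Rham local system, since these are closed under tensor operations and subquotients. As the Riemann--Hilbert functor is an exact tensor functor, $G_\dR\subset\tilde G_B$. Theorem \ref{input}(1) in degree zero, restricted to $x$, gives
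\[
(W\otimes B)^{G_\dR}=W^G\otimes B .
\]
Taking $W$ with kernel $G$ shows that $G_\dR\subset G$. Because $G$ is normal in $\tilde G$, every representation $U$ of $G_B$ embeds in some $W\otimes B$. This gives (1).

If $U$ is irreducible, we may replace $W$ by its $G$-socle, which is $\tilde G$-stable. The corresponding local system is geometrically semisimple. By Proposition \ref{polystable}(2), the group $G_\dR$ acts semisimply on $W\otimes B$, and hence on $U$. Part (1) applied to $\End U$ shows that its commutant is $B$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
By Chevalley's theorem, $G_\dR$ is the stabilizer of a line $\ell$ in a representation $U$ of $G_B$. Choose a composition series of $U$. The line $\ell$ embeds $G_\dR$-equivariantly in one of its graded pieces. By Lemma \ref{tannaka}(2) that piece is one-dimensional, given by a character $\chi$ of $G_B$. Thus $\ell\otimes\chi^{-1}$ is fixed pointwise by $G_\dR$. By Lemma \ref{tannaka}(1) it is fixed by $G$. So $G$ stabilizes $\ell$, and $G=G_\dR$.
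\end{proof}

\section{Positivity and applications}\label{sec positivity}

\subsection{Proof of Theorem \ref{positivity}}
Since $\bL\mapsto E$ is exact, $\bL$ and $\bL^{\mathrm{ss}}$ have the same Griffiths bundle. The local system $\bL^{\mathrm{ss}}$ is geometrically semisimple, because the geometric fundamental group is a normal subgroup. We may therefore assume that $\bL=\bL^{\mathrm{ss}}$.

The proof of Theorem \ref{variation}, with $X'=X$, gives an adapted Hodge metric on $E_\C$. By Griffiths' formula \cite[\S7]{Gr}, the curvature of the induced metric on $\lambda$ along a tangent vector $\xi$ is a positive constant times $\|\kappa(\xi)\|^2$.

We first extend this metric over the boundary. Take a coordinate polydisc in which $\partial$ is defined by $f=z_1\cdots z_k$. Let $e$ generate $\lambda$ there, and put $\varphi=-\log\|e\|^2$. Then $\varphi$ is plurisubharmonic away from $\partial$, and for every $\epsilon>0$
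\[
\epsilon\log|f|-C_\epsilon\le\varphi\le-\epsilon\log|f|+C_\epsilon .
\]
By the upper bound, $\varphi+\epsilon\log|f|$ extends plurisubharmonically. On a smaller concentric polydisc it is bounded by its maximum on the distinguished boundary, which does not meet $\partial$. Letting $\epsilon\to0$ shows that $\varphi$ is locally bounded above, so $\varphi$ itself extends plurisubharmonically. By the lower bound its Lelong numbers vanish. A line bundle with such a metric is nef \cite[Corollary 6.4]{Dem}. This proves (1).

Let $Z\subset\bar X_\C$ be any irreducible subvariety meeting $X_\C$ on which $\kappa$ is generically injective. On a resolution of $Z$, the metric pulls back to a singular metric with semipositive curvature. It is smooth and strictly positively curved on a nonempty open set. Hence $\lambda|_Z$ is big \cite[Theorem 1.2]{Bo}.

Conversely, let $Z$ be a curve over $\bar K$ along which $\kappa$ vanishes. On its normalization every $E^i$ is a Higgs subbundle. By Theorem \ref{curves} their degrees are nonpositive and sum to zero, so $\lambda\cdot Z=0$. This proves (2).

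In case (3), we have shown that $\lambda$ is nef, and big on every positive-dimensional complex subvariety meeting $X_\C$. By Nakamaye's theorem \cite{Na}, the augmented base locus of a nef and big line bundle is the union of the positive-dimensional subvarieties on which it is not big. For $\lambda$ this locus is therefore contained in $\partial$. A sufficiently divisible power of $\lambda$ embeds its complement, and this property descends to $K$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{hyperbolic}]
Apply Theorem \ref{variation} to $\bL^{\mathrm{ss}}$. The differential of the period map of $\V$ is $\kappa$. If a polarized complex variation has generically immersive period map, then the logarithmic cotangent and canonical bundles of its base are big \cite{BC}. If the period map is everywhere immersive, it induces a hermitian metric whose holomorphic sectional curvature is bounded above by a negative constant \cite[\S9]{GS}. This implies Kobayashi hyperbolicity.
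\end{proof}

\begin{proof}[Proof of Corollary \ref{uniform}]
The period domain of $\V$ is the bounded symmetric domain of $U(a,b)$, and the period map is a local biholomorphism. The pull-back of the invariant metric descends to the compact manifold $X_\C$, so it is complete. A local isometry from a complete manifold is a covering map. Since the domain is simply connected, the period map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
We follow Simpson's uniqueness argument \cite[\S4]{Si10}. Shift the Hodge filtration $F^\bullet$ so that $\Fil^i\subset F^i$ for every $i$, while $\Fil^i\not\subset F^{i+1}$ for some $i$. The identity of $D_\C$ then induces a nonzero morphism of Higgs bundles $\gr_{\Fil}D_\C\to\gr_FD_\C$.

The source is stable, by the proof of Proposition \ref{polystable} with $m=1$. The target is semistable of degree zero \cite{Si92}. So the morphism is injective. Its determinant is a nonzero global function, so it is an isomorphism, and the two filtrations agree.

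Under the last hypothesis, Theorems \ref{groups} and \ref{input}(1) show that $D_\C$ is irreducible and cohomologically rigid, with finite determinant. It therefore underlies a polarizable complex variation \cite[Lemma 4.5]{Si92}.
\end{proof}

\subsection{Examples}
The following examples mark the limits of the results.

\begin{eg}
The lattice $\bL_0$ is essential. The Gross--Hopkins period map gives a $\Q_p$-local system on the rigid projective line which has no lattice \cite{dJ}. Its filtered flat bundle is $\cO(-1)\subset\cO^2$ with the trivial connection, so its Griffiths bundle has negative degree.
\end{eg}

\begin{eg}
The Kodaira--Spencer map must be semisimplified. On an abelian variety $X$, division of the tautological point gives a de Rham extension $0\to V_pX\to\bL\to\Q_p\to0$. Its Higgs field is injective everywhere, but its Griffiths bundle is trivial.
\end{eg}

\begin{eg}\label{eg surface}
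The Griffiths bundle need not be semiample. Let $X$ be a compact quaternionic Shimura surface for a real quadratic field in which $p$ splits. Let $\bL$ be the adjoint local system at one prime above $p$. By \cite[Theorem 1.2]{DLLZ}, the bundle $\lambda$ is automorphic of weight $(k,0)$ with $k>0$. It is not numerically trivial, and no positive power of it has a nonzero section.
\end{eg}

\begin{eg}\label{eg tate}
The variation $\V$ may differ from $\bL$. On a Tate curve $\mathbb{G}_m/q^{\Z}$, the character $q\mapsto1+p$ of the covering group defines a de Rham local system of rank one. It is not unitary for any $\iota$, so it underlies no polarized variation.
\end{eg}

\end{document}
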